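\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\title{Erd\H{o}s--Szekeres up to an almost polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Erd\H{o}s and Szekeres conjectured that $ES(n)$, the number of points in general position in the plane needed to force a convex $n$-gon, equals $2^{n-2}+1$. The strongest upper bound in the literature is $2^{n+O(n^{1/3})}$, obtained by Hu, Shao and Shen. We prove that
$$ES(n)\le 2^{\,n+O(\log n\,\log\log n)}.$$
\end{abstract}

\section{Introduction}

This paper concerns one of the founding questions of Ramsey theory.

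\vskip 10pt
\noindent{\bf The Erd\H{o}s--Szekeres problem.}
How large is $ES(n)$, the least $N$ for which one can find a convex $n$-gon among any $N$ points in the plane with no three on a line?
\vskip 10pt

Erd\H{o}s and Szekeres~\cite{ES35,ES60} established that
$$2^{n-2}+1\le ES(n)\le\binom{2n-4}{n-2}+1,$$
and predicted equality on the left. Equality is known for $n\le6$, the last case being settled in~\cite{SP06}.

For eighty years the upper bound moved only by a constant factor, through the work of Chung and Graham~\cite{CG98}, Kleitman and Pachter~\cite{KP98}, T\'oth and Valtr~\cite{TV05}, Vlachos~\cite{V15}, Mojarrad and Vlachos~\cite{MV16}, and Norin and Yuditsky~\cite{NY16}. Suk~\cite{Suk17} then determined the exponential growth rate by proving $ES(n)\le2^{n+O(n^{2/3}\log n)}$. The error term in the exponent was lowered to $O(\sqrt{n\log n})$ by Holmsen, Mojarrad, Pach and Tardos~\cite{HMPT20}, and recently to $O(n^{1/3})$ by Hu, Shao and Shen~\cite{HSS26}.

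We show that the conjectured value is correct up to a factor $n^{O(\log\log n)}$.

\begin{theorem}\label{thm:main}
$$ES(n)\le 2^{\,n+O(\log n\,\log\log n)}.$$
\end{theorem}

The conjecture itself remains open, and our argument stops just short of a polynomial factor. It runs in $O(\log\log n)$ rounds, each of which loses $n^{O(1)}$.

Following Norin and Yuditsky~\cite{NY16}, we give the points distinct words in a two-letter alphabet. Related encodings were used by Moshkovitz and Shapira~\cite{MS14} and by Baek and Balko~\cite{BB25}. Words of length $n+K$ yield the bound $2^{n+K}$, so the aim is to reduce the excess $K$. Building a polygon from chains in two well-placed sets goes back to Suk~\cite{Suk17}. The closest earlier work is~\cite{HSS26}, where the excess is reduced repeatedly by joining chains among points with similar words. That paper also counts the intervals on which a word fluctuates, as we do in Section~\ref{sec:proof}. Its error term is the price of passing to a subset in which \emph{all} words are similar.

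We avoid that price by splitting the points into many parts, each with its own words, and requiring only that points with similar words come from few parts. Section~\ref{sec:encoding} sets this up. In Section~\ref{sec:shorten} we refine the parts until the words can no longer be shortened cheaply, which creates too many parts. In Section~\ref{sec:join} we show that the shortened words also bound the lengths of chains running through different parts. This lets us merge the parts again in Section~\ref{sec:proof}, replacing $K$ by roughly $K^{11/12}$ at polynomial cost.

\section{Encoding points}\label{sec:encoding}

Throughout, $n$ is large, logarithms are binary, and $P$ is a set of at most $2^{2n}$ points in general position containing no convex $n$-gon. After a small perturbation, no two lines spanned by $P$ are parallel.

A real number $\theta$ is a \emph{direction of $(x,y)$} if $y-x$ is a positive multiple of $(\cos\theta,\sin\theta)$. The \emph{directions of $\{x,y\}$} are those of $(x,y)$ and of $(y,x)$. A \emph{chain of length $k$} is a sequence $x_0,\dots,x_k$ in $P$ together with reals $\theta_1<\dots<\theta_k$, where $\theta_i$ is a direction of $(x_{i-1},x_i)$. Vectors with zero sum, listed in order of direction, are the sides of a convex polygon. Hence
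\begin{equation}\label{e:closed}
\text{a chain with $x_k=x_0$ and $\theta_k<\theta_1+2\pi$ has length $k<n$.}
\end{equation}

A \emph{counter of period $M\ge1$} is a nondecreasing right-continuous function $h:\R\to\Z$ such that $h(\theta+2\pi)=h(\theta)+M$, all jumps have size $1$, and no two jumps are at distance $\pi$. Its \emph{position} at $\theta$ is $(h(\theta),h(\theta+\pi))$, and its \emph{time} at $\theta$ is $h(\theta)+h(\theta+\pi)$. The time runs through all integers, and grows by $M$ when $\theta$ grows by $\pi$. The \emph{word} of $h$ is the function $\hat h:\Z\to\Z$ given by
$$\hat h(t)=h(\theta+\pi)-h(\theta),\qquad\text{where $h$ has time $t$ at $\theta$.}$$
Its steps $\hat h(t+1)-\hat h(t)$ are $\pm1$, and $\hat h(t+M)=M-\hat h(t)$. So any $M$ consecutive steps determine the word, and there are at most $2^M$ words of period $M$.

The \emph{distance} between two words of equal period is $\max_t|\hat h(t)-\hat h'(t)|$. Given counters $(h_p)$, the \emph{$h$-diameter} of a set of points is the diameter of the corresponding set of words. Recording the values at multiples of $\lfloor\log n\rfloor$ shows that
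\begin{equation}\label{e:cover}
\begin{gathered}
\text{the words of a given period $M\le2n$ can be covered}\\
\text{by $2^{o(n)}$ sets of diameter at most $\log n$.}
\end{gathered}
\end{equation}

A \emph{clock of period $M$} on $X\subseteq P$ is a family $(h_p)_{p\in X}$ of counters of period $M$ such that
\begin{equation}\label{e:clock}
h_y(\theta)>h_x(\theta)\quad\text{for all $x,y\in X$ and every direction $\theta$ of $(x,y)$.}
\end{equation}
By (\ref{e:clock}), the values $h_p(0)$ differ by less than $M$. Adding a common constant, we assume that $|h_p(0)|\le M$. When constructing a clock we may ignore the two conditions on jumps. Indeed, splitting the jumps and moving them slightly to the left changes no value on a prescribed finite set modulo $2\pi$.

\begin{lemma}\label{lem:basic}
Let $h$ be a clock on $X$, let $x,y\in X$ be distinct, and let $\theta$ be a direction of $\{x,y\}$. The positions of $h_x$ and $h_y$ at $\theta$ are incomparable in the coordinatewise order. Consequently $\hat h_x\ne\hat h_y$. Moreover, if $\hat h_x(t)=\hat h_y(t)$, then the times of $h_x$ and $h_y$ at $\theta$ are both less than $t$ or both greater than $t$.
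\end{lemma}

\begin{proof}
Apply (\ref{e:clock}) at $\theta$ and at $\theta+\pi$. For the consequences, note that any two positions of a single counter are comparable.
\end{proof}

New clocks will be assembled from pieces.

\begin{lemma}\label{lem:glue}
Let $h$ be a clock on $X$. For $p\in X$ let $\phi_0(p)<\dots<\phi_k(p)=\phi_0(p)+2\pi$, where $h_p(\phi_i(p))$ does not depend on $p$. For $1\le i\le k$ let $f^i_p$ be nondecreasing right-continuous integer functions with
$$f^i_p(\phi_{i-1}(p))=c_i,\qquad f^i_p(\phi_i(p))\le c_i+d_i .$$
Suppose that $f^i_y(\theta)>f^i_x(\theta)$ whenever a direction $\theta$ of $(x,y)$ lies in $[\phi_{i-1}(p),\phi_i(p))$ for both $p=x$ and $p=y$. Then $X$ has a clock $f$ with $f_p(\phi_i(p))-f_p(\phi_{i-1}(p))=d_i+1$ for all $i$ and $p$. In particular, $X$ has clocks of all periods at least $\sum_i(d_i+1)$.
\end{lemma}

\begin{proof}
On the piece $[\phi_{i-1}(p),\phi_i(p))$ put $f_p=f^i_p-c_i+\sum_{j<i}(d_j+1)$. Extend to $\R$ with period $\sum_i(d_i+1)$. Let $\theta$ be a direction of $(x,y)$. If $\theta$ lay in a later piece for $x$ than for $y$, we would have $h_x(\theta)\ge h_y(\theta)$, contrary to (\ref{e:clock}). If it lies in the same piece for both, or in a later piece for $y$, then $f_y(\theta)>f_x(\theta)$. Larger periods are obtained by increasing $d_k$.
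\end{proof}

Let $d$ be a positive integer, to be fixed in the next section. A counter $f$ \emph{dominates} a counter $g$ if
$$f(\theta')-f(\theta)\ge g(\theta')-g(\theta)-2d\qquad\text{whenever }\theta\le\theta'\le\theta+2\pi .$$
In that case each word nearly determines the other, given a little extra information.

\begin{lemma}\label{lem:label}
Let $\ell\le M\le2n$, and let $\eta\ge4d$ be an integer. Consider pairs $(f,g)$ of counters of periods $M$ and $\ell$ such that $f$ dominates $g$ and $|f(0)|,|g(0)|=O(n)$. These pairs can be given $n^{O(1+(M-\ell)/\eta)}$ labels with the following property. If $(f,g)$ and $(f',g')$ have the same label and $\hat g,\hat g'$ are at distance $\delta$, then $\hat f,\hat f'$ are at distance at most $2\delta+8\eta$. The same holds with the roles of $f$ and $g$ exchanged.
\end{lemma}

\begin{proof}
Put $D=f-g$ and let $\theta$ increase from $0$ to $\pi$. Record the positions of $f$ and $g$ at both ends, and whenever $D(\theta)$ or $D(\theta+\pi)$ differs by $\eta$ from its value at the previous record. The label is the list of records. By domination, each intermediate record raises $D(\theta)+D(\theta+\pi)$ by at least $\eta-2d\ge\eta/2$, and this sum never exceeds its initial value by more than $M-\ell+4d$. This bounds the number of labels.

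Suppose that two labels agree, and take $\theta\in[0,\pi]$. Between the corresponding two records of the second pair there is a $\theta'$ at which $g'$ has the time that $g$ has at $\theta$. These two positions differ by at most $\delta/2$ in each coordinate. So the positions of $f$ at $\theta$ and of $f'$ at $\theta'$ differ by at most $\delta/2+2\eta$ in each coordinate. As words have unit steps, $|\hat f(t)-\hat f'(t)|\le2\delta+8\eta$, where $t$ is the time of $f$ at $\theta$. These times cover a full period. The argument is symmetric in $f$ and $g$.
\end{proof}

Let $C_0$ be an absolute constant, specified in Section~\ref{sec:proof}. An \emph{encoding} of $Y\subseteq P$ with \emph{excess} $K$ and \emph{overlap} $\omega$ is a partition $\mc P$ of $Y$, with a clock $h$ of period $n+K$ on each part, such that every subset of $Y$ of $h$-diameter at most $K/C_0$ meets at most $\omega$ parts. By Lemma~\ref{lem:basic},
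\begin{equation}\label{e:count}
|Y|\le\omega\,2^{n+K}.
\end{equation}

The set $P$ has an encoding with excess $n$ and overlap $1$. For $\theta\in[0,\pi)$, let $h_p(\theta)$ be the maximum length of a chain ending at $p$ with directions in $[0,\theta]$. For $\theta\in[\pi,2\pi)$, let it be $n$ plus the maximum length of a chain ending at $p$ with directions in $[\pi,\theta]$. Such chains can be closed by one more edge, so they have length at most $n-2$ by (\ref{e:closed}). Thus $h$ extends to a clock of period $2n$.

Theorem~\ref{thm:main} will follow by iterating the next statement.

\begin{proposition}\label{prop:step}
There is an absolute constant $C\ge2$ with the following property. Let $\log n\le s\le\log^2n$ and $Cs\le K\le n$. Suppose that $|Y|\ge2^n$ and that $Y$ has an encoding with excess $K$ and overlap $\omega\le2^s$. Then some $Y'\subseteq Y$ with $|Y'|\ge|Y|/n$ has an encoding with excess at most $CK^{11/12}s^{1/12}$ and overlap at most $n^C\omega$.
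\end{proposition}

\section{Shortening the words}\label{sec:shorten}

Fix $Y$, $\mc P$ and $h$ as in Proposition~\ref{prop:step}, and put
$$M=n+K,\qquad\lambda=(K/s)^{1/6},\qquad d=\lceil K/\lambda\rceil .$$
Then $\lambda^5s\le d=o(n)$ and $\lambda\le n^{1/6}$. By the choice of $C$ we may assume that $\lambda$ exceeds any given constant. In particular, $32d\le K/C_0$. Implied constants are absolute, and do not depend on $C_0$ until the last paragraph of the proof of the proposition. A set of $O(n^{-10}|Y|)$ points is \emph{negligible}. For example, a set of $2^{n-d/2}$ points is negligible.

Let $Q=n^{C_1\lambda^3}$, where $C_1$ is an absolute constant fixed in Claim~\ref{c:test}. Suppose that $\mc G$ is a partition refining $\mc P$, with a clock $g$ on each part. A \emph{test} for $\mc G$ is a family of disjoint subsets of $Y$, each with a clock $f$ of period at most $5n$, such that every subset of a part of $\mc G$ of $h$-diameter at most $32d$ meets at most $Q$ members of the family. A point $p$ \emph{fails} the test if it lies in a member and $f_p$ does not dominate $g_p$.

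Call $p$ \emph{balanced} if any $64K$ consecutive steps of $\hat h_p$ include at least $K$ steps of each sign.

\begin{lemma}\label{lem:stable}
There are $\mc G$ and $g$ as above, an integer $\ell$ with $n-2d\le\ell\le M$, and a set $Y_1\subseteq Y$ with $|Y_1|\ge|Y|/(3\lambda)$, such that the counters $\mu_p=g_p-g_p(0)+h_p(0)$ satisfy the following.
\begin{itemize}
\item[(a)] Every test for $\mc G$ is failed by at most $n^{-10}|Y|$ points.
\item[(b)] Each $p\in Y_1$ is balanced, and $\mu_p$ has period $\ell$ and is dominated by $h_p$.
\item[(c)] Each word equals $\hat\mu_p$ for at most $2^d$ points $p\in Y_1$.
\item[(d)] Only $2^{o(n)}$ parts of $\mc G$ meet $Y_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $\mc G=\mc P$ and $g=h$. A part is at \emph{stage $k$} if its clock has period $M-kd$. Suppose that some test is failed by more than $n^{-10}|Y|$ points. For each failing point $p$ choose $\theta\in[0,2\pi)$ and $\theta'\in(\theta,\theta+2\pi)$ violating domination. Group the failing points by their part of $\mc G$, their member of the test, and the four values of $f_p$ and $g_p$ at $\theta$ and $\theta'$. On each group apply Lemma~\ref{lem:glue} with the clock $g$, using $f$ on $[\theta,\theta']$ and $g$ on $[\theta',\theta+2\pi]$. As $2d-2\ge d$, this gives a clock whose period is smaller by exactly $d$. Make each group a new part, and repeat.

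Periods remain positive, so the process ends after at most $2n^{11}$ rounds. At that point (a) holds. In each round, a subset of one part of $h$-diameter at most $32d$ meets at most $Qn^{O(1)}$ new parts. Hence, by induction on $k$, any set of $h$-diameter at most $32d$ meets at most $\omega(Qn^{O(1)})^k$ of the parts ever created at stage $k$.

The partition $\mc P$ with the clocks $h$ is a test, so $h_p$ dominates $\mu_p$ outside a negligible set, which we discard. Consider the points at stage $k$ with a given word $\hat\mu_p$. Split them by the constant $\mu_p-g_p$ and by the label of $(h_p,\mu_p)$ from Lemma~\ref{lem:label} with $\eta=4d$. This gives $n^{O(k+1)}$ sets of $h$-diameter at most $32d$, each with at most one point in each part of $\mc G$. So the number of such points is at most
$$\omega\,(Qn^{O(1)})^{k+1}\le2^{\,s+O((k+1)d/\lambda^2)}.$$
For $k>\lambda+1$ it follows that at most $2^{n-(k-\lambda)d/2}$ points are at stage $k$, as there are at most $2^{M-kd}$ words. These points form a negligible set. For $k\le\lambda+1$ the displayed bound is at most $2^d$, and $M-kd\ge n-2d$.

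If $M\le32K$ then every point is balanced, since $2M$ consecutive steps include exactly $M$ of each sign. Otherwise apply Hoeffding's inequality to $\min(M,64K)$ consecutive steps. It shows that at most $\omega2^M\cdot2Me^{-4K}$ points are unbalanced, which is negligible. Let $Y_1$ consist of the remaining points at the most popular stage $k\le\lambda+1$, and put $\ell=M-kd$. Then (b) and (c) hold, and (d) follows from (\ref{e:cover}).
\end{proof}

By (b), and because $M-\ell=O(K)$, every $p\in Y_1$ satisfies
\begin{equation}\label{e:near}
\begin{aligned}
h_p(\theta)-\mu_p(\theta)&=O(K)&&\text{for }\theta=O(1),\\
\hat h_p(t)-\hat\mu_p(t)&=O(K)&&\text{for }t=O(n).
\end{aligned}
\end{equation}
For each $p$ and $t\in\Z$ fix a real $\theta_p(t)$ at which $h_p$ has time $t$, in such a way that $\theta_p(t+M)=\theta_p(t)+\pi$.

\begin{lemma}\label{lem:sync}
Let $x,y\in Y_1$ lie in one part of $\mc P$, and let $\theta$ be a direction of $\{x,y\}$. If the position of $h_x$ at $\theta$ is within $O(K)$ of the position of $h_y$ at time $t$, then $h_y$ has time $t+O(K)$ at $\theta$.
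\end{lemma}

\begin{proof}
Otherwise, since $y$ is balanced, the position of $h_y$ at $\theta$ is larger in both coordinates than that of $h_x$, or smaller in both. This contradicts Lemma~\ref{lem:basic}.
\end{proof}

\section{Joining chains}\label{sec:join}

In this section $\rho$ is an integer with $100d\le\rho\le K$, and $Y_2\subseteq Y_1$ is a set of size $N\ge|Y|/n$. A set is \emph{close} if its $\mu$-diameter is at most $\rho$. Let $C_2$ be an absolute constant, fixed in the proof of Proposition~\ref{prop:join}. A partition $\mc Q$ of $Y_2$ refining $\mc P$ is \emph{$\rho$-regular} if it satisfies two conditions.
\begin{itemize}
\item[(R1)] It has $2^{o(n)}$ parts, and each part of $\mc G$ meets $n^{O(\lambda^3)}$ of them.
\item[(R2)] For every part $X$ and every interval $J$ of length $C_2K$, one of the following holds. Either each word $\hat\mu_p$ with $p\in X$ varies by $O(\rho)$ on $J$. Or $\mu$ is a clock on $X$, and every subinterval of $J$ of length $\rho$ contains an integer at which all these words agree.
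\end{itemize}
Fix such a partition. A family of disjoint sets, each inside a part of $\mc Q$, is \emph{thin} if every close subset of a part of $\mc Q$ meets $n^{O(1)}$ of its members. The exponent will always be an absolute constant independent of $C_1$.

\begin{claim}\label{c:test}
A thin family, with a clock of period at most $5n$ on each member, is a test.
\end{claim}

\begin{proof}
Take a subset of $Y_2$ of $h$-diameter at most $32d$ inside a part of $\mc G$. Lemma~\ref{lem:label} with $\eta=4d$ splits it into $n^{O(\lambda)}$ sets of $\mu$-diameter at most $96d\le\rho$. By (R1) it therefore meets $n^{O(\lambda^3)}$ members. We choose $C_1$ so that this is at most $Q$.
\end{proof}

A \emph{$t$-class} is a maximal subset of a part of $\mc Q$ on which $\hat h_p(t)$ is constant. The $t$-classes and the $(t+M)$-classes coincide. Let $x,y$ lie in one $t$-class. By Lemma~\ref{lem:basic}, at any direction of $\{x,y\}$ the times of $h_x$ and $h_y$ are both less than $t$ or both greater than $t$. We call the direction \emph{before $t$} or \emph{after $t$} accordingly.

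A pair $(A,t)$ is \emph{uniform} if $A$ lies in a $t$-class and the number
$$H(A,t)=\mu_p(\theta_p(t)+\pi)-\mu_p(\theta_p(t))$$
is the same for all $p\in A$. Let $F(A,t)$ be the maximum length of a chain in $A$ whose directions are all after $t$ and before $t+M$. The \emph{surplus} of $(A,t)$ is $F(A,t)-H(A,t)$. For a uniform pair, $A$ has a clock $f$ of period at most $5n$ with
\begin{equation}\label{e:half}
f_p(\theta_p(t+M))-f_p(\theta_p(t))=F(A,t)+1\qquad(p\in A).
\end{equation}
To see this, apply Lemma~\ref{lem:glue}. On $[\theta_p(t),\theta_p(t+M)]$ use the maximum length of such a chain that ends at $p$ and has directions at most $\theta$. On the other half-turn use $h$.

The rest of this section proves the following.

\begin{proposition}\label{prop:join}
If $Y_2$ has a $\rho$-regular partition, then $\ell\le n+O(\rho)$. Moreover, for each integer $0\le v<2M$ there is a thin family covering all but $n^{-2}N$ points of $Y_2$, in which every member $A$ belongs to a uniform pair $(A,t)$ of surplus $O(\rho)$ with $[v,v+1]\subseteq[t,t+M]$ modulo $2M$.
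\end{proposition}

We treat $v=0$. For other values, add $v$ to all times.

\medskip
We first order the classes, in the manner of the allowable sequences of Goodman and Pollack~\cite{GP80}. For distinct $x,y$ in a $t$-class, write $x\prec_ty$ if the first direction of $\{x,y\}$ after $t$ is a direction of $(x,y)$. For sets, $A\prec_tB$ means that $x\prec_ty$ for all $x\in A$ and $y\in B$. When $x\prec_0y$, let $\theta(x,y)$ be the first direction of $\{x,y\}$ after $0$. The times of $h_x$ and $h_y$ at $\theta(x,y)$ lie in $(0,M)$.

\begin{claim}\label{c:order}
The relation $\prec_t$ is a linear order on each $t$-class, and the following hold.
\begin{itemize}
\item[(a)] If $x\prec_0y\prec_0z$, then $\theta(x,z)$ lies strictly between $\theta(x,y)$ and $\theta(y,z)$.
\item[(b)] If $x\prec_0y$ lie in one $j$-class, $0\le j\le M$, then $x\prec_jy$ exactly when $\theta(x,y)$ is after $j$.
\item[(c)] If $x,y$ lie in one $j$-class and in one $(j+1)$-class, then $\prec_j$ and $\prec_{j+1}$ agree on them.
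\end{itemize}
\end{claim}

\begin{proof}
Take three points in a $t$-class. Any two of their pairs share a point, and the time of that point is nondecreasing. So there is a real $\phi$ such that a direction of any of the three pairs is after $t$ exactly when it exceeds $\phi$. On these three points, $x\prec_ty$ then means that $(x,y)$ has a direction in $(\phi,\phi+\pi)$. This gives transitivity, and also (a), since $z-x=(y-x)+(z-y)$. Part (b) holds because $\theta(x,y)+\pi$ is after $M$. Part (c) holds because no direction of $\{x,y\}$ occurs at time $j$ or $j+1$.
\end{proof}

Next we cut the classes into cells, just finely enough that close sets are spread over many cells. Halve each $t$-class repeatedly in the order $\prec_t$. This gives \emph{intervals} of depths $0,1,\dots,2n$, and those of depth $2n$ have at most one point. Put $R=n^{30}$. Given a partition $\mc A$ with $2^{o(n)}$ parts, each inside a $t$-class, we \emph{cut $\mc A$ along $\prec_t$} as follows.

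For $i=0,1,\dots,2n$ in turn, and for as long as possible, pick a close set of $R$ unused points that lie in one part of $\mc A$ and in distinct intervals of depth $i$. Call this set a \emph{group}, and assign to each of its points the interval of depth $i$ containing it. A \emph{cell} consists of the points of one part of $\mc A$ that are assigned the same interval of the same depth.

Consider a close subset of a part of $\mc A$. After round $i$ its unused points meet fewer than $R$ intervals of depth $i$, and so fewer than $2R$ of depth $i+1$. It therefore meets at most $4nR$ cells, and has fewer than $R$ points that are never used. By (\ref{e:cover}), there are $2^{o(n)}$ cells and $2^{o(n)}$ unused points in total.

We use this procedure in three ways.
\begin{itemize}
\item Cut the $0$-classes along $\prec_0$, obtaining \emph{coarse} groups and cells.
\item Cut the coarse cells along $\prec_0$, obtaining \emph{fine} groups and cells.
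\item For each $0\le j\le M$, cut the intersections of fine cells with $j$-classes along $\prec_j$, obtaining \emph{$j$-groups} and \emph{$j$-cells}.
\end{itemize}
For each $j$ the $j$-cells form a thin family. The $2^{o(n)}$ points left unused at some step do not affect the estimates below, and we do not select them.

\begin{claim}\label{c:ladders}
Let $Z\subseteq Y_2$ with $|Z|\ge n^{-2}N/4$, and let $m=n^3$. There are an index $j$ and points $p_1,\dots,p_m,q_1,\dots,q_m\in Z$, forming a set of $\mu$-diameter at most $7\rho$ in one $0$-class, whose $j$-cells $U_a\ni p_a$ and $V_b\ni q_b$ satisfy the following.
\begin{itemize}
\item $U_a\prec_0V_b$ for all $a,b$.
\item For each $x\in\bigcup_aU_a$, the sets $\{\theta(x,y):y\in V_b\}$, $b=1,\dots,m$, occur on the real line one after another, in increasing or in decreasing order.
\item The same holds for each $y\in\bigcup_bV_b$ and the sets $\{\theta(x,y):x\in U_a\}$.
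\end{itemize}
\end{claim}

\begin{proof}
Put $r=n^8$. A \emph{$j$-ladder} is a sequence of $r$ points in one coarse cell and one $j$-class, of $\mu$-diameter at most $3\rho$, whose $j$-cells are increasing in $\prec_0$ and monotone in $\prec_j$. It is \emph{rising} or \emph{falling} according as the cells increase or decrease in $\prec_j$.

We show that every $Z'\subseteq Y_2$ with $|Z'|\ge n^{-4}N$ contains a $j$-ladder. Choose $Z''\subseteq Z'$ of size $\Omega(n^{-6}N)$ on which $\hat h_p(j)$ and the depth assigned in the $j$-th cut are constant. At most $r^2N/R$ points of $Z''$ lie in $j$-groups with fewer than $r^2$ points of $Z''$. At least $n^{-7}N$ other points of $Z''$ remain, so some fine group contains $r^2$ of them. Replace these one at a time by points of $Z''$ from their own $j$-groups, so that the replacements are assigned distinct $\prec_j$-intervals. These intervals have equal depth and lie in one $j$-class, so they are disjoint. The replacements stay in the original fine cells, which lie in disjoint $\prec_0$-intervals. The monotone subsequence theorem~\cite{ES35} now gives a $j$-ladder.

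For each $j$, cover all but $n^{-4}N$ points of $Z$ by disjoint $j$-ladders in $Z$. All but $O(n^{-3}N)$ points of $Z$ lie, for every $j$, in one of these ladders and outside its first and last $m$ places. Every $0$-ladder is rising and every $M$-ladder is falling. So each such point has an index $j$ for which its $j$-ladder is rising and its $(j+1)$-ladder is falling. At least $n^{-6}N$ of these points share the values of $j$, $\hat h_p(j)$ and $\hat h_p(j+1)$. Two of them, say $p\prec_0q$, lie in one coarse group. Their coarse cells lie in disjoint $\prec_0$-intervals.

Suppose first that $q\prec_jp$. Take the $m$ points following $p$ in its $j$-ladder, and the $m$ points preceding $q$ in its $j$-ladder. Their cells satisfy $U_a\prec_0V_b$ and $V_b\prec_jU_a$. By Claim~\ref{c:order}(b), the directions $\theta(\cdot,\cdot)$ between the two ladders are before $j$, and those between different cells of one ladder are after $j$. Let $x\in U_a$, $y\in V_b$ and $y'\in V_{b'}$ with $b<b'$. Then $\theta(x,y')<\theta(y,y')$, so $\theta(x,y)<\theta(x,y')$ by Claim~\ref{c:order}(a). Likewise, for $x\in U_a$ and $x'\in U_{a'}$ with $a<a'$ we have $\theta(x,x')>\theta(x,y)$, and so $\theta(x,y)>\theta(x',y)$.

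Otherwise $p\prec_{j+1}q$, by Claim~\ref{c:order}(c). Make the same selection from the falling $(j+1)$-ladders. Now the directions between the ladders are after $j+1$ and those within a ladder are before $j+1$. The same argument applies with the inequalities reversed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:join}]
For $0\le j,t\le M$, split each $j$-cell according to the positions of $h_p$ and $\mu_p$ at $\theta_p(t)$. Call the resulting sets \emph{base sets of type $(j,t)$}. A uniform pair $(A,t')$ is \emph{large} if $A$ is contained in some base set and has at least an $n^{-9}$ fraction of its points. A close subset of a part of $\mc Q$ meets $n^{O(1)}$ base sets. Hence every disjoint family of sets from large pairs is thin.

Choose a maximal disjoint family $\mc D$ of large pairs with surplus less than $-2d-1$. With the clocks (\ref{e:half}) it is a test, and all its points fail. So it covers at most $n^{-10}|Y|\le n^{-9}N$ points. Among the other points, choose a maximal disjoint family $\mc S$ of large pairs $(A,t)$ with $[0,1]\subseteq[t,t+M]$ modulo $2M$ and surplus at most $n-\ell+C_3\rho$. Here $C_3$ is a sufficiently large constant. Let $Z_0$ be the set of points of $Y_2$ covered by neither family.

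It suffices to show that $|Z_0|<n^{-2}N/2$. Indeed, $\mc S$ is then the required family, because $\ell\ge n-2d$. It is also nonempty, and its members have surplus at least $-2d-1$ by the maximality of $\mc D$. This gives $\ell\le n+O(\rho)$.

Suppose that $|Z_0|\ge n^{-2}N/2$. Remove from $Z_0$ each point belonging to a base set with less than an $n^{-5}$ fraction of its points in $Z_0$. This removes at most $(M+1)^2n^{-5}N$ points. Apply Claim~\ref{c:ladders} to the rest.

Say that $x\in U_a$ is \emph{steady on $V_b$} if the time of $h_x$ at $\theta(x,y)$ is the same for all $y\in V_b$. Define steadiness of $y\in V_b$ on $U_a$ in the same way. The times lie in $(0,M)$, so by Claim~\ref{c:ladders} each point is unsteady on at most $M$ cells. Fix $a$. For all but $O(M^2)$ values of $b$, the point $p_a$ is steady on $V_b$, and so is at least half of $A\cap Z_0$ for every base set $A\ni p_a$ of a type $(j,\cdot)$. The symmetric statement holds for fixed $b$. Since $m=n^3$, some pair $(a,b)$ has both properties. Fix it.

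Let $\tau$ and $\tau'$ be the times of $h_{p_a}$ and $h_{q_b}$ at $\theta(p_a,q_b)$. Let $A\ni p_a$ and $B\ni q_b$ be the base sets of types $(j,\tau)$ and $(j,\tau')$. By the pigeonhole principle applied to the steady points, there are large pairs $(A',t)$ and $(B',t')$ with $A'\subseteq A\cap Z_0$, $B'\subseteq B\cap Z_0$ and $0<t,t'<M$ such that
\begin{equation}\label{e:steady}
\text{$h_x$ has time $t$ and $h_y$ has time $t'$ at $\theta(x,y)$ for all $x\in A'$, $y\in B'$.}
\end{equation}
Only $O(n^3)$ combinations of the time, the value of $\hat h$ and the value of $H$ are possible, so the pairs are indeed large. The pair $(A',t+M)$ is also large, and $H(A',t+M)=\ell-H(A',t)$.

Take chains $y_0,\dots,y_k$ attaining $F(B',t')$ and $x_0,\dots,x_{k'}$ attaining $F(A',t+M)$. Form the closed sequence
$$x_{k'},\ y_0,\dots,y_k,\ x_0,\dots,x_{k'},$$
giving the two new edges the directions $\theta(x_{k'},y_0)$ and $\theta(x_0,y_k)+\pi$. Compare times at each junction using (\ref{e:steady}). This shows that the directions increase and that the last is less than the first plus $2\pi$. By (\ref{e:closed}),
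\begin{equation}\label{e:polygon}
F(A',t+M)+F(B',t')<n .
\end{equation}

We now compare $H(A',t)$ with $H(B',t')$. Fix $x\in A'$ and $y\in B'$, and put $\theta=\theta(x,y)$. The words $\hat\mu_{p_a}$ and $\hat\mu_{q_b}$ are within $7\rho$. So (\ref{e:near}) and Lemma~\ref{lem:sync} give $\tau'=\tau+O(K)$. As $q_b$ is steady on $U_a$, the counter $h_{q_b}$ has time $\tau'$ at $\theta(x,q_b)$. Its position there is within $O(K)$ of the position of $h_{p_a}$ at time $\tau$, which is also the position of $h_x$ at time $\tau$. Lemma~\ref{lem:sync} gives $t=\tau+O(K)$, and symmetrically $t'=\tau+O(K)$.

By (\ref{e:near}), the times of $\mu_x$ at $\theta$ and $\theta_x(\tau)$, and those of $\mu_y$ at $\theta$ and $\theta_y(\tau')$, are all $\tau+O(K)$. The implied constant does not depend on $\mc Q$. We choose $C_2$ so that these four times lie in an interval $J$ of length $C_2K$, at distance more than $K$ from its ends. We claim that
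\begin{equation}\label{e:match}
\mu_y(\theta+\pi)-\mu_y(\theta)=\mu_x(\theta+\pi)-\mu_x(\theta)+O(\rho).
\end{equation}
Suppose the first alternative of (R2) holds. By the definition of base sets, $\hat\mu_x$ agrees with $\hat\mu_{p_a}$ somewhere in $J$, and $\hat\mu_y$ agrees with $\hat\mu_{q_b}$ somewhere in $J$. All four words vary by $O(\rho)$ on $J$, and (\ref{e:match}) follows. Suppose the second alternative holds. By Lemma~\ref{lem:basic}, the times of $\mu_x$ and $\mu_y$ at $\theta$ lie between the same two consecutive times of agreement. These are $O(\rho)$ apart, and (\ref{e:match}) follows again.

The position of $h_x$ is constant between $\theta$ and $\theta_x(t)$, and $h_x$ dominates $\mu_x$. So $\mu_x(\theta+\pi)-\mu_x(\theta)=H(A',t)+O(d)$, and similarly for $y$. Therefore
$$H(A',t+M)+H(B',t')=\ell+O(\rho).$$
By (\ref{e:polygon}), the surpluses of $(A',t+M)$ and $(B',t')$ add up to at most $n-\ell+O(\rho)$. The second is at least $-2d-1$, by the maximality of $\mc D$. So the first is at most $n-\ell+C_3\rho$. Finally, $[t+M,t+2M]$ contains $[2M,2M+1]$. Thus $(A',t+M)$ could be added to $\mc S$, a contradiction.
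\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We apply Proposition~\ref{prop:join} twice. The first application bounds $\ell$, which forces most of the words $\hat\mu_p$ to fluctuate little. The second can then be made with $\mc P$ itself as the regular partition.

Divide $[0,\ell]$ into \emph{blocks} with integer ends and lengths between $K/3$ and $K$, and repeat them with period $\ell$. A block is \emph{$\rho$-rough} for a word if the word varies by more than $\rho$ on it. For a uniformly random word, the blocks of one period are rough independently. By the maximal form of Hoeffding's inequality, each is $\rho$-rough with probability at most $2e^{-\rho^2/(8K)}$.

\begin{claim}\label{c:length}
$\ell\le n+O(d)$.
\end{claim}

\begin{proof}
Let $\rho=100d$. Then $\rho^2/(8K)\ge1250K/\lambda^2$, and $K/\lambda^2\ge\lambda^4\log n$. So a random word has at least $\lambda^2$ rough blocks per period with probability at most $e^{-1000K}$. By Lemma~\ref{lem:stable}(c), the points of $Y_1$ with such a word $\hat\mu_p$ form a negligible set. Let $Y_2$ be the rest of $Y_1$.

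Fix a set $\Gamma\subseteq\Z$ of period $\ell$ with gaps between $\rho/3$ and $\rho$. Partition $Y_2$ according to the part of $\mc G$, the constant $\mu_p-g_p$, the set of rough blocks of $\hat\mu_p$, and the values of $\hat\mu_p$ at the elements of $\Gamma$ within distance $C_2K$ of a rough block. There are $O(\lambda^2K/\rho)=O(\lambda^3)$ such elements per period. With Lemma~\ref{lem:stable}(d), this gives (R1). An interval of length $C_2K$ satisfies the first alternative of (R2) if it meets no rough block, and the second alternative otherwise. So Proposition~\ref{prop:join} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Now let $\rho=\lceil C_4K/\sqrt\lambda\,\rceil$, where $C_4$ is a large constant. As $\lambda$ is large, $100d\le\rho\le K$. By Lemma~\ref{lem:stable}(c) and Claim~\ref{c:length}, the number of $p\in Y_1$ for which $\hat\mu_p$ has a $\rho$-rough block is at most
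$$2^{n+O(d)}\cdot2n\,e^{-C_4^2d/16},$$
which is negligible. Let $Y_2$ be the rest of $Y_1$. The restriction of $\mc P$ to $Y_2$ has $2^{o(n)}$ parts by (\ref{e:cover}), so it is $\rho$-regular.

Take the families given by Proposition~\ref{prop:join} for all $0\le v<2M$. With the clocks (\ref{e:half}), each of them is a test. Discard the points that are uncovered by, or fail, at least one of them. This removes $O(|Y_2|/n)$ points.

Let $p$ be a remaining point. The intervals $[t,t+M]$ of the pairs $(A,t)$ containing $p$ cover the circle $\R/2M\Z$. A minimal subcover covers no point three times, so it has at most four members. Hence there are integers $0\le t_0<\dots<t_k=t_0+2M$, with $k\le4$ and $t_0<2M$, such that each $[t_{i-1},t_i]$ lies modulo $2M$ in the interval of a pair $(A_i,\cdot)$ containing $p$. Let $f^i$ be the clock on $A_i$.

Over its whole interval, $f^i_p$ increases by at most $O(\rho)$ more than $\mu_p$, because the surplus is $O(\rho)$. Over the portions before and after $[t_{i-1},t_i]$, it increases by at least as much as $\mu_p$, up to $2d$ each, because it dominates $\mu_p$. Therefore
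$$f^i_p(\theta_p(t_i))-f^i_p(\theta_p(t_{i-1}))\le\mu_p(\theta_p(t_i))-\mu_p(\theta_p(t_{i-1}))+O(\rho).$$

Partition the remaining points according to the numbers $t_i$, the pairs chosen, and the values of $h_p$ and $f^i_p$ at $\theta_p(t_{i-1})$ and $\theta_p(t_i)$. The resulting partition $\mc P'$ is thin. Sum the last inequality over $i$ and apply Lemma~\ref{lem:glue}. Each part of $\mc P'$ then has clocks of all periods at least $\ell+O(\rho)$. By Claim~\ref{c:length}, there is an integer constant $C_5$ such that each part has a clock $h'$ of period $n+K'\ge\ell$, where
$$K'=C_5\rho=O(K^{11/12}s^{1/12}).$$
These clocks form one more test. Let $Y'$ be the set of remaining points that do not fail it. Then $|Y'|\ge|Y_2|/2\ge|Y|/n$, and $h'_p$ dominates $\mu_p$ for all $p\in Y'$.

We now set $C_0=4C_5$ and bound the overlap. Let $S\subseteq Y'$ have $h'$-diameter at most $K'/C_0=\rho/4$. Apply Lemma~\ref{lem:label} to the pairs $(h'_p,\mu_p)$ with $\eta=\lfloor\rho/16\rfloor$. Since $n+K'-\ell=O(\rho)$, this splits $S$ into $n^{O(1)}$ close sets. Apply the lemma again, to the pairs $(h_p,\mu_p)$ with $\eta=\lfloor K/(16C_0)\rfloor$. This splits each close set into $n^{O(1)}$ sets of $h$-diameter at most $2\rho+K/(2C_0)$, which is at most $K/C_0$ because $\lambda$ is large. Each of these sets meets at most $\omega$ parts of $\mc P$. Within each such part it meets $n^{O(1)}$ parts of $\mc P'$, by thinness. So $S$ meets at most $n^{O(1)}\omega$ parts of $\mc P'$.
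\end{proof}

It remains to iterate. Let $C$ be the constant of Proposition~\ref{prop:step}, and put $s=17C\log n\log\log n$. Suppose that $P$ has $\lceil2^{n+(C^{24}+3)s}\rceil$ points. Start from the encoding of $P$ with excess $n$ and overlap $1$, and apply Proposition~\ref{prop:step} as long as $\kappa=K/s$ is at least $C^{24}$. Each application replaces $\kappa$ by at most $C\kappa^{11/12}\le\kappa^{23/24}$. So there are at most $17\log\log n$ applications. Throughout, the overlap is at most $2^s$ and $|Y|\ge2^{-s}|P|\ge2^n$, as the proposition requires. At the end, (\ref{e:count}) gives
$$2^{-s}|P|\le|Y|\le2^s\cdot2^{n+C^{24}s},$$
contrary to the choice of $|P|$. Every set of this size in general position therefore contains a convex $n$-gon, and Theorem~\ref{thm:main} follows. \qed

\end{document}
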